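\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\be}{\bar\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cri}{\mathrm{cr}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title[Columnar solutions of the inviscid IPM equation]{Nonlinear inviscid damping near non-monotone columnar solutions of the incompressible porous medium equation}
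\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid incompressible porous medium equation (IPM) on the two-dimensional torus, near steady states made of rising and sinking columns, such as $\rho=\cos y$ with $y$ horizontal. These states carry a non-monotone shear flow. We prove that each of them is asymptotically stable under small Sobolev deformations of its level sets, provided only that the critical points of its profile are nondegenerate. There is no spectral, symmetry or Gevrey assumption. The perturbed solution is smooth for all time, its density and velocity converge to a nearby columnar state, and its $H^m$ norm grows at least like $t^{m-1}$ for $m\ge2$. The proof uses coordinates attached to the level sets, in which the echoes of the shear flow are not amplified.
\end{abstract}
\maketitle

\section{Introduction}

An incompressible fluid without diffusion can return to equilibrium in at least two ways. Gravity may damp some of its motions, as Elgindi \cite{El} showed for a stably stratified porous medium. A shear flow may also mix the perturbation until it no longer generates any velocity. This second mechanism, inviscid damping, is fragile. For the Euler equation it has been established nonlinearly near monotone shear flows, for Gevrey perturbations \cite{BM,IJ,MZ}. Nonlinear echoes obstruct lower regularity \cite{DM}, and critical points of the shear are a further obstacle.

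The purpose of this paper is to show that, in a porous medium, inviscid damping survives both finite regularity and critical points.

\subsection{The inviscid IPM equation}
We work on $\T^2=(\mathbb R/2\pi\mathbb Z)^2$. To keep the usual notation for shear flows, we let the $x$-axis point in the direction of gravity, so that $y$ is horizontal. The equation is
\begin{equation}\label{IPM}
\p_t\rho+u\cdot\nabla\rho=0,\qquad u=\rho e_1-\nabla\Pi,\qquad\div u=0 .
\end{equation}
Smooth data give a unique local smooth solution, which continues as long as $\int\|\nabla\rho\|_{L^\infty}dt$ is finite (see \cite{CGO}; the proof is the same on the torus). Zheng \cite{Zh} recently proved that some smooth solutions on $\T^2$ blow up in finite time.

\subsection{The steady states}
In a closed container every steady state is horizontally layered and at rest \cite[Lemma 1.1]{El}. On the torus there are also the \emph{columnar} states
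$$\rho=U(y),\qquad u=U(y)e_1 .$$
They idealize the fingers and plumes of convection in porous media \cite{HNL}. A nonconstant periodic density is always top-heavy somewhere if it is horizontally layered, and always has a non-monotone shear if it is columnar. So neither of the two known mechanisms applies in its usual form.

\begin{thm}[Main result]\label{main}
There is an absolute constant $s$ with the following property. Let $U_0\in C^\infty(\T)$ have only nondegenerate critical points, and let $\delta>0$. There are $\epsilon_0,C>0$ such that, if
$$\rho_0(x,y)=U_0\big(y+\zeta(x,y)\big),\qquad\zeta\in C^\infty(\T^2),\qquad\|\zeta\|_{H^s}\le\epsilon\le\epsilon_0,$$
then the solution of \eqref{IPM} is smooth for all $t\ge0$. Moreover, there is a smooth rearrangement $U(y)$ of $\rho_0$, with $\|U-U_0\|_{C^{10}}\le C\epsilon$, such that:
\begin{enumerate}
\item For all $t\ge0$, $\|\rho-U\|_{W^{1,\infty}}\le C\epsilon$ and
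$$\|\rho-U\|_{L^\infty}+\|u-Ue_1\|_{L^\infty}\le C\epsilon(1+t)^{-1/2}.$$
\item For all $T\ge1$,
$$\Big(\frac1T\int_T^{2T}\|\rho-U\|_{L^\infty}^2dt\Big)^{\frac12}\le C\epsilon T^{-1+\delta},\qquad
\Big(\frac1T\int_T^{2T}\|u_2\|_{L^2}^2dt\Big)^{\frac12}\le C\epsilon T^{-\frac32+\delta}.$$
\item The curves $y+\zeta=\mathrm{const}$ are carried by the flow to graphs $y=v+h(t,x,v)$ on which $\rho=U(v)$. As $t\to\infty$, $\p_vh(t,x+tU(v),v)$ converges uniformly to a function $g_\infty(x,v)$, which vanishes wherever $U'(v)=0$.
\item If $\p_x\zeta\not\equiv0$, then $\liminf_{t\to\infty}t^{1-m}\|\rho(t)\|_{H^m}>0$ for every $m\ge2$.
\end{enumerate}
\end{thm}

\begin{rema}
The theorem covers every composition of $U_0$ with a diffeomorphism close to the identity, area preserving or not. These perturbations keep the topology of the level sets, and some such restriction is necessary. For $\rho_0=U_0(y)+\epsilon\cos x$, the superlevel sets close to the maximum are unions of discs. They remain so as long as the solution is smooth, and therefore $\rho$ cannot converge uniformly to a function of $y$.
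\end{rema}

\begin{rema}
We have not optimized $s$, and the proof gives a very large value. Degenerate critical points are not treated.
\end{rema}

\subsection{Comparison with other results}
The stability theorem of \cite{El} has been extended to a channel \cite{CCL}, and to general decreasing stratifications and sharp regularity \cite{Pa,BJPW,BCSW,LL}. In the channel, stratifications with a top-heavy region are unstable \cite{BMN}. In all of these stability results the fluid is at rest, and the damping comes from a strictly stable background gradient. Here there is no background gradient, and the linearized flow conserves a norm. For a vertical layer with thermal diffusion, linear stability goes back to Gill \cite{Gi}.

Kiselev and Yao \cite{KY} proved that certain solutions must have unbounded derivatives if they exist globally. Theorem \ref{main} gives, for a different class of data and in the same setting as \cite{Zh}, both global existence and growth.

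For the Euler equation near non-monotone shear flows, linear damping and the depletion of vorticity at critical points are understood under spectral assumptions \cite{BoM,WZZ,BCJ}. On the other hand, there are nontrivial steady states arbitrarily close to the Kolmogorov flow on the square torus \cite{CEW}. As far as we know, Theorem \ref{main} is the first nonlinear inviscid damping theorem in Sobolev regularity near a non-monotone shear flow.

\subsection{The ideas behind the proof}
We use the level sets as coordinates. Such isopycnal coordinates were used near stratified states in \cite{BCSW}; see also \cite{Pa,BJPW}. They remove all transport across the shear, and they make the linearized operator the self-adjoint operator $\PP U\PP$, where $\PP$ is the Leray projection. A flux identity and the maximum principle then give resolvent bounds for every profile, uniformly in the frequency. The compactness argument we use for this follows \cite{WZZ}.

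We regard the nonlinear problem as a Volterra equation for the pressure, as in Landau damping \cite{MV,FR}. An echo, in which the mode $l$ at time $t$ excites the mode $k$ at time $lt/k$, turns out to have gain $O(\epsilon)$ uniformly in time and frequency. This is what allows finite regularity. Near a critical point mixing is too slow to give integrable decay. We show that the perturbation is depleted there, also for the nonlinear problem.

The decay estimates lose derivatives in $x$, and we recover them from an energy estimate. Its main commutator has a coefficient which does not decay. We cut time into short intervals, as in \cite{BC}, apply Kato's smoothing estimate \cite{Ka} on each, and bound the commutator as an integral of Young's type \cite{Yo}.

\subsection{Organization of the paper}
Section 2 contains the change of coordinates and the linear estimates. Section 3 proves Theorem \ref{main}. We write $\la a\ra=1+|a|$. The subscripts $1,2$ denote components, and $j,k,l$ denote Fourier coefficients in $x$.

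\section{Linearized equation and linearized decay}

\subsection{The equation in level set coordinates}
Label each curve $y+\zeta=\mathrm{const}$ by its mean position $v$. The curves become $y=v+h_0(x,v)$ with $\int h_0\,dx=0$, and $\rho_0=U(v)$ on them. This defines the rearrangement $U$, and $\|U-U_0\|_{C^{10}}+\|h_0\|_{H^{s-7}}\lesssim\epsilon$. Constants below depend on $U$ only through $\|U\|_{C^{10}}$ and $\min(|U'|+|U''|)$.

Let $y=v+h(t,x,v)$ be the transported curves. Let $p$ and $G$ be the values of $\Pi$ and $\nabla\Pi$ at $(x,v+h)$. From now on $\nabla=(\p_x,\p_v)$, and
$$\sigma=1+h_v,\qquad w=(h_v,-h_x),\qquad D_t=\p_t+U(v)\p_x .$$
The kinematic condition and incompressibility read
\begin{equation}\label{kin}
h_t+(U-G_1)h_x=-G_2,\qquad\sigma_t+\p_x\big((U-G_1)\sigma\big)=0 .
\end{equation}
The flux of $u$ through each curve vanishes, so $\int h\,dx=0$ for all time. Put $q=G+G_1w$. By \eqref{kin} and the chain rule,
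\begin{equation}\label{sys}
D_th=-q_2,\qquad D_tw=\p_xq,\qquad\div q=-U'h_x,\qquad\nabla p=G+G_2\nabla h .
\end{equation}
Hence $q=\nabla p+F$, where
\begin{equation}\label{F}
F_1=h_vp_x-h_xp_v,\qquad F_2=-h_xG_1-h_vG_2 .
\end{equation}
Solving the last two relations of \eqref{sys} for $\p_vG$ gives
\begin{equation}\label{CR}
\begin{aligned}
(1+h_x^2)\p_vG_1&=\sigma\p_xG_2+h_x(U'h_x+\sigma\p_xG_1),\\
(1+h_x^2)\p_vG_2&=-U'h_x-\sigma\p_xG_1+\sigma h_x\p_xG_2 .
\end{aligned}
\end{equation}

For the rest of this section we fix a frequency $k\ge1$, so that $\nabla=(ik,\p_v)$, and study
\begin{equation}\label{lin}
\p_tw+ikUw=ik(\nabla p+F),\qquad\div w=0 .
\end{equation}
Negative frequencies follow by conjugation. Let $\PP$ and $\QQ$ be the orthogonal projections of $L^2(\T;\mathbb C^2)$ onto divergence-free fields and gradients. Set $L=\PP U\PP$ and $\cO=\QQ U\PP$. Then
\begin{equation}\label{duh}
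\nabla p=\cO e^{-ik(t-t_0)L}w(t_0)+\cK F,\qquad
\cK F=ik\int_{t_0}^t\cO e^{-ik(t-s)L}\PP F(s)\,ds-\QQ F(t).
\end{equation}
Under the Laplace transform $\hat F(c)=\int e^{ikct}F\,dt$, the operator $\cK$ becomes
$$\cR(c)=\cO(L-c)^{-1}\PP-\QQ .$$
Equivalently, $\cR(c)F=\nabla p$, where $(U-c)w=\nabla p+F$ and $\div w=0$.

\subsection{A basic lemma}
For $c\notin\mathbb R$ put
$$V=U-c,\qquad\omega=|U'|+|V|^{1/2},\qquad\Gamma=|V|+k^{-1}|U'|+k^{-2}.$$

\begin{lemm}\label{res}
Suppose that, on $\T$,
\begin{equation}\label{ode}
P'=k(VH+f),\qquad H'=kP/V+k\phi_1+\phi_2' .
\end{equation}
Then, uniformly in $k$ and $c$,
\begin{gather}
\|H\|_2+\|P/\Gamma\|_2\lesssim\|\phi\|_2+k^2\|f\|_\infty,\label{R1}\\
|P|\lesssim\big(k^{1/2}|V|+k^{-1/2}\omega\big)\big(\|\phi\|_2+k^2\|f\|_\infty\log(2+1/\omega)\big).\label{R2}
\end{gather}
\end{lemm}

\begin{proof}
Given $v_0$, use the variable $s=k(v-v_0)$ and divide $V,P,f$ by $\Gamma(v_0)$. This gives \eqref{ode} with $k=1$. The new $V$ is locally bounded in $C^4$, has constant imaginary part, and satisfies $|V|+|V'|+|V''|\gtrsim1$ at $s=0$. The new $f$ is at most $k^2\|f\|_\infty$. Also $\la s\ra^{-2}\lesssim\Gamma(v)/\Gamma(v_0)\lesssim\la s\ra^2$.

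\emph{Step 1: Local bounds.} In the rescaled variables, suppose that $P,H,\phi$ are bounded in $L^2(J)$ and $f$ in $L^\infty(J)$, where $J$ has length comparable to $1$. Then $P$ is bounded in $H^1(J)$. For any primitive $\Theta$ of $1/V$,
\begin{equation}\label{Theta}
(H-\phi_2-\Theta P)'=\phi_1-\Theta(VH+f).
\end{equation}
If $|V'|\gtrsim1$ on $J$, we can take $|\Theta|\lesssim\log(2+1/|V|)$, and $H-\phi_2-\Theta P$ is bounded.

Suppose instead that $J$ is centered at a critical point $s_*$, that $|V''|\gtrsim1$ on $J$, and that $|V(s_*)|$ is small. In a Morse coordinate $z$ we have $V=\pm(z^2-\xi^2)$ with $\operatorname{Im}\xi>0$, and $\omega\approx|z|+|\xi|$. On each half of $J$ choose $\Theta$ to vanish at the outer endpoint. Freezing the Jacobian at $z=\pm|\operatorname{Re}\xi|$ changes $\Theta$ by $O(\log(2+1/\omega))$. Explicit integration therefore gives
$$|\Theta|\lesssim\omega^{-1}\log(2+\omega^2/|V|).$$
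Since $\int_{\mathbb R}(z^2-\xi^2)^{-1}dz=\pi i/\xi$, the jump of $\Theta$ at $s_*$ has size $\gtrsim1/|\xi|$. By \eqref{Theta},
$$|H-\phi_2-\Theta P|\lesssim1+\|f\|_\infty\log(2+1/\omega)$$
on both halves. As $H-\phi_2$ is continuous, this bounds $P(s_*)/\xi$. Integrating $P'=VH+f$ from $s_*$, we get
\begin{equation}\label{loc1}
|P|\lesssim\omega\big(1+\|f\|_\infty\log(2+1/\omega)\big).
\end{equation}
In both cases we conclude that
\begin{equation}\label{loc2}
|H-\phi_2|\lesssim\log^2(2+1/|V|).
\end{equation}

\emph{Step 2: Proof of \eqref{R1}.} If it fails, there is a sequence of profiles, parameters and solutions such that $e=|H|^2+|P/\Gamma|^2$ satisfies $\int e>n(\|\phi\|_2^2+k^4\|f\|_\infty^2)$. By averaging in $v_0$, we find $v_0$ with
$$\int_{\mathbb R}\big(e+n|\phi|^2+nk^4\|f\|_\infty^2\big)(v_0+s/k)\,\la s\ra^{-2}ds<8\int_{-1}^1e(v_0+s/k)\,ds .$$
Normalize the last integral to $1$ and rescale at $v_0$. Then $\phi_n\to0$ in $L^2_{\rm loc}$ and $f_n\to0$ uniformly, while $P_n,H_n$ are bounded in a polynomially weighted $L^2$ space.

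Along a subsequence $V_n\to V$. The limit is periodic if $k$ stays bounded, and is a nonzero polynomial of degree at most $2$ if $k\to\infty$. Its zeros are isolated and of order at most $2$. We may assume that $P_n\to P$ locally uniformly, and that $H_n-\phi_{2,n}\to H$ locally uniformly away from the zeros. By \eqref{loc2}, $H_n\to H$ in $L^2_{\rm loc}$. Thus $(P,H)\ne0$. Away from the zeros $P'=VH$ and $H'=P/V$, so $P\not\equiv0$.

In the polynomial case $Y=V^{-1/2}P$ solves $Y''=(1+O(s^{-2}))Y$ for large $|s|$. It has at most polynomial growth, so $P$ and $H$ decay exponentially.

Let $\nu_n=-\operatorname{Im}V_n$. If $a,b$ are not zeros of $V$, then \eqref{ode} gives the flux identity
$$\operatorname{Im}(\bar PH)\Big|_a^b=\lim_{n\to\infty}\nu_n\int_a^b\big(|H_n|^2+|P_n/V_n|^2\big)ds .$$
The left side vanishes when $b-a$ is a period, and tends to $0$ as $b,-a\to\infty$ in the polynomial case. So $\nu_n|P_n/V_n|^2\to0$ in $L^1_{\rm loc}$.

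If $\operatorname{Im}V\neq0$, this gives $P\equiv0$. If $V$ is real, it shows that $P$ vanishes at each simple zero of $V$, where $|\nu_n||V_n|^{-2}$ converges to a positive point mass. By \eqref{loc1}, $P$ also vanishes at each double zero. On every component of $\{V\ne0\}$ the real equation $(P'/V)'=P/V$ obeys the maximum principle. Hence $P\equiv0$, a contradiction.

\emph{Step 3: Proof of \eqref{R2}.} Let $c_1$ be small. Where $\omega\ge c_1/k$ we have $\Gamma\lesssim|V|+\omega/k$, and we use \eqref{R1} and the Sobolev inequality on an interval of length $1/k$. Where $\omega\le c_1/k$ we rescale at the nearest critical point and use \eqref{R1} and \eqref{loc1}.
\end{proof}

We will use the lemma by duality. Given $\phi$ with $\|\phi\|_2=1$, set $w^*=\phi-(L-\bar c)^{-1}\PP(\bar V\phi)$. Then $\bar Vw^*$ is a gradient and $\div w^*=\div\phi$. It follows that $\la\cR(c)F,\phi\ra=-\la F,w^*\ra$, that is,
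\begin{equation}\label{dual}
\la\cR(c)F,\phi\ra=-\int F_1\frac{P^*}V\,dv-\int F_2H^*\,dv,
\qquad P^*=V\overline{w_1^*},\quad H^*=\overline{w_2^*}.
\end{equation}
Up to constant factors of modulus one, $(P^*,H^*)$ solves \eqref{ode} with $f=0$. Therefore
\begin{equation}\label{star}
\|H^*\|_2+\|P^*/\Gamma\|_2\lesssim1,\qquad|P^*|\lesssim k^{1/2}|V|+k^{-1/2}\omega,\qquad|(P^*)'|=k|VH^*| .
\end{equation}

We also need to locate the zeros of $V$. Let $c=\lambda+i\nu$, where $\nu>0$ and $\lambda$ is not a critical value. For each of the boundedly many solutions $v_i$ of $U=\lambda$, put
$$R_i=c_0|U'(v_i)|\min\big(|U'(v_i)|,1/k\big),$$
with $c_0$ small. If $\nu\le R_i$, let $J_i$ be the component of $\{|U-\lambda|\le R_i\}$ containing $v_i$. By nondegeneracy,
\begin{equation}\label{Ji}
|U'|\approx\omega\approx|U'(v_i)|\ \text{ on }J_i,\qquad|V|\gtrsim\min(\omega/k,\omega^2)\ \text{ outside }\textstyle\bigcup J_i .
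\end{equation}

\subsection{Space-time estimates}
Part (d) of the next proposition is the bound on echoes.

\begin{prop}\label{st}
On any bounded time interval, with $\|\cdot\|$ the norm of $L^2_tL^2_v$:
\begin{enumerate}
\item[(a)] $\|\cO e^{-iktL}w\|\lesssim k^{-1}\|w\|_2$.
\item[(b)] $\|\cK F\|\lesssim\|F\|+\|F\|_{L^1_tL^2_v}$.
\item[(c)] $\|\cK(F_2e_2)\|\lesssim\|F_2\|$.
\item[(d)] If $k=j+l$ with $l\ne0$, then for all functions $m(t,v)$ and $p_l(t,v)$,
$$\|\cK(e^{-ijtU}m\,il\,p_l\,e_1)\|\lesssim\la j\ra^2\Big(\sup_t\|m\|_{C^{1/4}}+\int\|\p_tm\|_{C^{1/4}}dt\Big)\big\|(il\,p_l,\p_vp_l)\big\| .$$
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{dual}, $\|\cR(c)(F_2e_2)\|_2\lesssim\|F_2\|_2$, and Plancherel's theorem gives (c). If $\QQ\phi=\nabla\varphi$, then
\begin{equation}\label{Ostar}
\cO^*\phi=\PP U\QQ\phi=-\PP(U'\varphi\,e_2).
\end{equation}
Since $\|\varphi\|_2\le\|\phi\|_2/k$, we get $\|\cO(L-c)^{-1}\cO^*\|\lesssim1/k$ for all $c\notin\mathbb R$. By Kato's theorem \cite{Ka}, such a bound implies $\int_{\mathbb R}\|\cO e^{-i\tau L}w\|_2^2d\tau\lesssim\|w\|_2^2/k$. This is (a), and (b) follows by Minkowski's inequality.

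For (d), write $m(t)=m(t_0)+\int_{t_0}^t\p_tm$. By Minkowski's inequality we may assume that $m$ is independent of $t$ and that $\|m\|_{C^{1/4}}=1$. Let $c=\lambda+i\nu$ and
$$b(\theta,v)=\int e^{i\theta t-k\nu t}\,il\,p_l\,dt,\qquad B(\theta)=\|b(\theta)\|_2+k^{-1}\|\p_vb(\theta)\|_2 .$$
Then $\hat F_1=m(v)\,b(k\lambda-jU(v),v)$. Moreover $|b|\lesssim k^{1/2}B$ and $|b(\theta,v)-b(\theta,v')|\le k|v-v'|^{1/2}B$. We claim that
\begin{equation}\label{max}
\|\cR(c)\hat F\|_2\lesssim\|\hat F\|_2+\cM B(l\lambda)+\mathcal Sb(l\lambda)+\sum_{U'(v_*)=0}\cM B\big(k\lambda-jU(v_*)\big).
\end{equation}
Here $\cM$ is the Hardy--Littlewood maximal function. $\mathcal S$ is the maximal truncated Hilbert transform for functions with values in $H^1(\T)$, normed as in the definition of $B$. If $j=0$, both maximal functions are replaced by $B$. They are bounded on $L^2(\mathbb R)$. Integrating the square of \eqref{max} in $\lambda$ and letting $\nu\to0$ proves (d), because $k/|l|$ and $|l|/k$ are at most $\la j\ra$.

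To prove \eqref{max} we split the integral $\int\hat F_1P^*/V$ in \eqref{dual} into three regions.

Outside $\bigcup J_i$ and where $\omega\ge c_1/k$, we have $|V|\gtrsim\Gamma$. This region contributes $O(\|\hat F\|_2)$.

Outside $\bigcup J_i$ and where $\omega\le c_1/k$, we are within $O(1/k)$ of a critical point $v_*$. There $V=\pm(z^2-\xi^2)$ and $|V|\gtrsim z^2+|\xi|^2$. By \eqref{star}, $|P^*(v_*)|\lesssim k^{-1/2}|\xi|$. Integrating $(P^*)'$ from $v_*$ gives
$$|P^*/V|\lesssim k^{1/2}+k^{-1/2}|\xi|/(z^2+|\xi|^2).$$
The first term contributes $O(\|\hat F\|_2)$. In the variable $z^2$ the second is $k^{-1/2}$ times a decreasing kernel of bounded integral, so it gives the last term of \eqref{max}.

On $J_i$ use the variable $y=U-\lambda$. The integral becomes
$$\int_{|y|\le R_i}\frac{\beta(y)\,b(l\lambda-jy,v(y))}{y-i\nu}\,dy,\qquad\beta=\frac{mP^*}{|U'|} .$$
Here $|v-v_i|\lesssim\min(\omega,1/k)|y|/R_i$. So \eqref{star} and \eqref{Ji} give
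$$|\beta|\lesssim k^{-1/2},\qquad|\beta(y)-\beta(0)|\lesssim k^{-1/2}|y/R_i|^{1/4},\qquad|b(\theta,v)-b(\theta,v_i)|\lesssim k^{1/2}|y/R_i|^{1/2}B(\theta).$$
Replacing $\beta(y)$ by $\beta(0)$ and $v(y)$ by $v_i$ therefore costs $O(\cM B(l\lambda))$. What remains is $O((\mathcal Sb+\cM B)(l\lambda))$.
\end{proof}

\subsection{Linear decay}
Let $|a|_{\cri}$ be the maximum of $|a|$ over the critical points of $U$. Let $|a|_*$ be the supremum of $|\int_Ja|$ over all arcs $J$. For every $\eta>0$,
\begin{equation}\label{osc}
|e^{i\tau U}a|_*\lesssim\la\tau\ra^{-1/2}|a|_{\cri}+\la\tau\ra^{-1+\eta}\|a\|_{\Lip}.
\end{equation}
To see this, note that $|a|\lesssim|a|_{\cri}+|U'|\,\|a\|_{\Lip}$, and integrate by parts where $|U'|\ge\la\tau\ra^{-1/2}$.

\begin{prop}\label{dec}
Let $\delta>0$, $R\ge1/2$ and $|\tau_0|\le R/2$. Then
$$\big\|\cO e^{-i\tau L}\PP(e^{i\tau_0U}F_1,F_2)\big\|_{L^2(\tau\ge R;L^2_v)}
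\lesssim k^4R^{-1+\delta}\big(\|F_1\|_{\Lip}+|\tau_0|^{1/2}|F_1|_{\cri}+\|F_2\|_\infty\big).$$
\end{prop}

\begin{proof}
By Proposition \ref{st}(a) we may assume $R\ge4$. First let $\tau_0=0$. Subtracting $\nabla(F_1/ik)$, we may also assume $F_1=0$ and $\|F_2\|_\infty=1$.

Let $c=\lambda+i/R$ and $w=(L-c)^{-1}\PP F$. Then $P=Vw_1$ and $H=iw_2$ solve \eqref{ode} with $\phi=0$ and $|f|=|F_2|$. We have $\p_c\,\cO(L-c)^{-1}\PP F=\cR(c)w$. This is $O(|c|^{-2})$ for large $|c|$. For bounded $c$, \eqref{dual} gives
$$\la\cR(c)w,\phi\ra=-\int\frac{PP^*}{V^2}\,dv+O(k^2).$$
Let $d\ge1/R$ be the distance from $c$ to the critical values, so that $\omega\gtrsim d^{1/2}$. By Lemma \ref{res},
$$|P|\lesssim k^{5/2}\omega\log R,\qquad|P^*|\lesssim k^{1/2}\omega,\qquad\|H\|_2\lesssim k^2 .$$

Take the intervals $J_i$ defined with $k$ replaced by $1$. Outside them $|V|\gtrsim\omega^2$, and $\int\omega^{-2}dv\lesssim d^{-1/2}$. On $J_i$ we integrate by parts:
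$$\int_{J_i}\frac{PP^*}{V^2}=-\frac{PP^*}{U'V}\Big|_{\p J_i}+\int_{J_i}\frac1V\Big(\frac{PP^*}{U'}\Big)' .$$
We use $|V|\approx\omega^2$ on $\p J_i$, the bound $\int_{J_i}|V|^{-1}\lesssim d^{-1/2}\log R$, and the equations for $P'$ and $(P^*)'$. Altogether $\|\cR(c)w\|_2\lesssim k^4d^{-1/2}\log^2R$. By Plancherel's theorem,
$$\|\tau e^{-\tau/R}\cO e^{-i\tau L}\PP F\|_{L^2(\tau>0;L^2_v)}\lesssim k^4\log^{5/2}R .$$
Summing over dyadic multiples of $R$ proves the case $\tau_0=0$, with $\log^{5/2}R$ in place of $R^\delta$.

For general $\tau_0$ and $F=F_1e_1$, differentiate $e^{-i(\tau-\tau_0+r)L}\PP e^{irU}F$ in $r$ to get
$$e^{-i\tau L}\PP e^{i\tau_0U}F=e^{-i(\tau-\tau_0)L}\PP F+i\int_0^{\tau_0}e^{-i(\tau-\tau_0+r)L}\,\PP U\QQ(e^{irU}F)\,dr .$$
By \eqref{Ostar}, $\PP U\QQ(e^{irU}F)=-\PP(U'\varphi e_2)$ with $\varphi=ik(\p_v^2-k^2)^{-1}(e^{irU}F_1)$. The kernel of this operator has bounded variation, so $\|\varphi\|_\infty\lesssim|e^{irU}F_1|_*$. The first case and \eqref{osc} finish the proof.
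\end{proof}

\section{The proof of Theorem \ref{main}}

\subsection{The continuity argument}
Fix $\kappa=10^{-6}$, $N=3\cdot10^6$ and $s=N+10$, and assume $\delta\le10^{-8}$. We write
$$\|f\|_{(r)}=\sup_v\|f(\cdot,v)\|_{H^r_x},\qquad\|f\|_{(r,2)}=\|f\|_{H^r_xL^2_v}.$$
Given $T_*>0$ and $T\in\{1,2,4,\dots\}$, let $I_T=\{t\in[0,T_*]:T\le1+t\le2T\}$. We write $L^p_T$ for $L^p(I_T)$. In pointwise bounds it is understood that $t\in I_T$.

Let $A$ be a large constant, and set $\ep=A\epsilon$ and $\be=A^{1/2}\ep$. Implicit constants do not depend on $A$, $T$ or $T_*$. We choose $\epsilon_0$ last, so that $A^2\ep$ is as small as we need. Assume that on $[0,T_*]$
\begin{align}
\big\|\|\nabla p\|_{(40,2)}\big\|_{L^2_T}&\le\ep T^{-1+\delta},\tag{B1}\\
\|\p_x^Nw\|_2&\le\ep\la t\ra^{\kappa N},\tag{B2}\\
\|h\|_{L^2_TL^\infty}&\le A\ep T^{-0.49},\tag{B3}\\
\|w\|_{(90)}&\le A\ep .\tag{B4}
\end{align}
We will improve each bound by a factor $1/2$. Define
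$$\gamma(t)=\|G\|_{(91)}+\|\p_vG_1\|_{(90)}+\|\nabla p\|_{(88)}+\|p_{xv}\|_{(88)} .$$

\begin{lemm}\label{first}
We have $\|\nabla\p_x^NG\|_2\lesssim\ep T^{\kappa N}$ and
\begin{equation}\label{gam}
\big\|\|h\|_{(92)}\big\|_{L^2_T}\lesssim A\ep T^{-0.48},\qquad\|h\|_{(92)}\lesssim A\ep T^{-1/2},\qquad\|\gamma\|_{L^2_T}\lesssim\be T^{-7/10}.
\end{equation}
Moreover, for both $(r,\eta)=(39,\delta)$ and $(r,\eta)=(80,10^{-3})$,
\begin{equation}\label{G1}
\big\|\|G_1\|_{(r)}+\|q\|_{(r,2)}\big\|_{L^2_T}\lesssim\be T^{-1+\eta}.
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{CR}, the divergence and curl of $G$ have the form $\mathcal B(w)\p_xG+U'\mathcal C(h_x)$, where $\mathcal B,\mathcal C$ are smooth and vanish at $0$. Applying $\p_x^2$ and using (B4) gives $\|\p_xG\|_\infty\lesssim\|\nabla\p_x^2G\|_2\lesssim1$. Applying $\p_x^N$ and using Moser's inequalities in $x$ gives the first claim.

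Consequently the modes $|k|\ge T^{2\kappa}$ of $h$ and $G$ are $O(\ep T^{-2}|k|^{-100})$ in $H^1_v$. On the remaining modes each $x$-derivative costs at most $T^{2\kappa}$. With (B3), this gives the first bound in \eqref{gam}.

By (B4), $\|G\|_{(40,2)}+\|q\|_{(40,2)}\lesssim\|\nabla p\|_{(40,2)}$. By \eqref{CR}, $\|\p_vG\|_2\lesssim\|G\|_{(1,2)}+\|h\|_{(1)}$. The inequality $\|f\|_\infty^2\lesssim\|f\|_2\|f\|_{H^1}$ in $v$ then gives $\|\|G\|_{(91)}\|_{L^2_T}\lesssim\be T^{-0.73}$. The same inequality in time on $I_{T/2}\cup I_T$, with $D_th=-q_2$, gives $\|h\|_{(0)}\lesssim A\ep T^{-0.6}$. This yields the second bound in \eqref{gam}. The third follows, since $\|\p_vG_1\|_{(90)}\lesssim\|G\|_{(91)}+\|h\|_{(91)}^2$ and $p_{xv}=\p_x(\sigma G_2)$.

Finally $G_1=p_x-h_xG_2$ and $\|p_x\|_{(39)}\lesssim\|\nabla p\|_{(40,2)}$. This proves \eqref{G1} for $r=39$. The case $r=80$ costs a further $T^{82\kappa}$.
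\end{proof}

\subsection{Scattering and depletion}
For a function $f$ let $\tilde f(t,x,v)=f(t,x+tU(v),v)$. Put $g=\widetilde{h_v}$ and $\varsigma=1+g$. By \eqref{kin}, $\p_tg=\p_x(\varsigma\tilde G_1)$, that is,
\begin{equation}\label{gdot}
\p_tg_j=\sum_le^{iltU}b_{j,l},\qquad b_{j,l}=ij\,\varsigma_{j-l}G_{1,l}.
\end{equation}
The zero mode of $g$ vanishes.

\begin{prop}\label{prof}
We have $\|w\|_{(90)}\lesssim\be$. For either pair $(r,\eta)$ in \eqref{G1}, the following hold with $\mu_j=\be\la j\ra^{25-r}$.
\begin{enumerate}
\item[(a)] $|\p_vg_j|\lesssim\mu_j(1+|U'|T^{1/2+\eta})$, and
$$\|\p_tg_j\|_{L^1_TL^\infty}\lesssim\mu_jT^{-1/2+\eta},\qquad\|\p_tg_j\|_{L^1_TC^{1/4}}\lesssim\mu_jT^{-1/5}.$$
\item[(b)] $|g_j|\lesssim\mu_jT^{3\eta}(|U'|+T^{-1/2})$.
\item[(c)] $g_j(t)=a_j(t)+\sum_l\int_0^te^{ilsU}a_{j,l}(s)\,ds$, where $|a_{j,l}|_{\cri}=0$ and
$$\|a_j\|_{\Lip}+T^{1/2}|a_j|_{\cri}\lesssim\mu_jT^{3\eta},\qquad\|a_{j,l}\|_{L^2_T\Lip}\lesssim\mu_j\la l\ra^{-12}T^{-1/2+3\eta}.$$
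\item[(d)] $\|h_j\|_{L^2_TL^\infty}\lesssim\mu_jT^{-1/2+4\eta}$ and $\|U'h_j\|_{L^1_TL^\infty}\lesssim\mu_j$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof the exponent of $\la j\ra$ in $\mu_j$ starts at $16-r$ and may increase from line to line. It never exceeds $25-r$.

For fixed $v$, the equations \eqref{kin} are transport equations in $x$, and $\int\gamma\,dt\lesssim\be$. The usual Sobolev estimate in $x$ gives $\|w\|_{(90)}\lesssim\be$. Apply the same estimate in $H^{r-2}_x$ to
$$\p_tg_v=\p_x(g_v\tilde G_1)+\p_x\big(\varsigma\,(\widetilde{\p_vG_1}+tU'\p_x\tilde G_1)\big).$$
With \eqref{G1}, it gives the first bound in (a). Hence
\begin{equation}\label{bb}
T^{1/2}\|b_{j,l}\|_{L^2_TL^\infty}\lesssim\mu_j\la l\ra^{-12}T^{-1/2+\eta},\qquad
\|b_{j,l}\|_{L^2_T\Lip}\lesssim\mu_j\la l\ra^{-12}T^{-1/2+2\eta}.
\end{equation}
By \eqref{gdot} we get the second bound in (a), and also $\|\p_tg_j\|_{L^1_T\Lip}\lesssim\mu_jT^{1/2+\eta}$. Interpolation gives the third bound.

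\emph{Proof of (b).} Since $\div q=-U'h_x$, every smooth $\psi$ vanishing near the critical points satisfies
\begin{equation}\label{test}
\Big|\int\psi h_j\,dv\Big|\lesssim_\psi\|q_j\|_2 .
\end{equation}
Let $v_*$ be a critical point and $\varphi$ a cutoff equal to $1$ near $v_*$, with small support. Taking $\psi=\varphi'$, we get $\int\varphi e^{-ijtU}g_j\,dv=O(\|q_j\|_2)$.

Let $\mathcal J(\tau)=\int\varphi e^{i\tau(U-U(v_*))}dv$. By stationary phase, $|\mathcal J(\tau)|\approx|\tau|^{-1/2}$ for large $|\tau|$, and $|\mathcal J'|\lesssim\la\tau\ra^{-3/2}$. In particular $\|\mathcal J(\cdot+\tau)-\mathcal J\|_{L^1}\lesssim\la\tau\ra^{1/2}$. By \eqref{osc},
$$\int\varphi e^{i(\tau-jt)U}b\,dv=e^{i(\tau-jt)U(v_*)}b(v_*)\mathcal J(\tau-jt)+O\big(\la\tau-jt\ra^{-1+\eta}\|b\|_{\Lip}\big).$$
Apply this to each term of $g_j(t)=g_j(0)+\sum_l\int_0^te^{ilsU}b_{j,l}\,ds$, and replace $\mathcal J(ls-jt)$ by $\mathcal J(-jt)$. The main terms add up to $e^{-ijtU(v_*)}\mathcal J(-jt)g_j(t,v_*)$. Integrating the errors in $t$ and using \eqref{bb}, we find
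$$\int_{I_T}|\mathcal J(-jt)|\,|g_j(t,v_*)|\,dt\lesssim\mu_jT^{3\eta}.$$
If $T$ is large and $2T-1\le T_*$, then $|g_j(t,v_*)|\lesssim\mu_jT^{-1/2+3\eta}$ at some $t\in I_T$. By (a), the same holds throughout $I_T\cup I_{2T}$. So it holds for all $T$.

For a general $v$ with $|U'(v)|\le1$, choose $t'\le t$ with $\la t'\ra=\min(\la t\ra,|U'(v)|^{-2})$. By (a), both $g_j(t,v)-g_j(t',v)$ and $g_j(t',v)-g_j(t',v_*)$ are $O(\mu_j\la t'\ra^{-1/2+\eta})$, where $v_*$ is the nearest critical point. This proves (b).

\emph{Proof of (c).} Let $\chi_t=\chi(\la t\ra^{1/2}U')$, where $\chi$ is a cutoff equal to $1$ near $0$. Differentiating $(1-\chi_t)g_j$ gives the formula, with
$$a_j=\chi_tg_j(t)+(1-\chi_0)g_j(0),\qquad a_{j,l}=(1-\chi_s)b_{j,l}-\mathbf 1_{l=0}\,(\p_s\chi_s)g_j .$$
On the support of $\chi_t$ we have $|g_j|\lesssim\mu_jT^{-1/2+3\eta}$ and $|\p_vg_j|\lesssim\mu_jT^\eta$. The bounds follow from this and \eqref{bb}.

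\emph{Proof of (d).} We may assume $T\ge2$. Since $\p_vh_j=e^{-ijtU}g_j$, the bounds \eqref{test}, \eqref{osc} and (c) give
$$\|h_j(t)\|_\infty\lesssim\|q_j\|_2+\mu_jT^{-1+4\eta}+\sum_l\int_0^t\la jt-ls\ra^{-1+\eta}\|a_{j,l}(s)\|_{\Lip}\,ds .$$
The part $|ls|\le T/4$ of the sum is $O(\mu_jT^{-1+4\eta})$. On the rest, $s\ge T/(4|l|)$, and the kernel has norm $O(T^\eta)$ on $L^2$ by Schur's test. This proves the first bound.

For the second bound we cannot lose any power of $T$. Insert (c) for $\varsigma_{j-l}$ in the time integral of \eqref{gdot}. This writes $g_j(t)$ as a superposition of functions $e^{i\tau U}a$ from a family independent of $t$. Since $\int\la s\ra^{4\eta}\gamma\,ds\lesssim\be$, the total of $\log(2+|\tau|)\|a\|_{\Lip}$ over the family is $O(\mu_j)$. If $v$ lies in an interval of monotonicity of $U$ and $v'$ is near the middle of that interval, integration by parts gives
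$$\Big|U'(v)\int_{v'}^ve^{i(\tau-jt)U}a\Big|\lesssim\la\tau-jt\ra^{-1}\|a\|_{\Lip}.$$
Average in $v'$ using \eqref{test}, and note that $\int_{I_T}\la\tau-jt\ra^{-1}dt\lesssim\log(2+|\tau|)$. This proves the second bound.
\end{proof}

For large $A$, Proposition \ref{prof} improves (B3) and (B4).

\subsection{Energy estimates}
In this subsection $\p=\p_x$, $W=\p^Nw$ and $\cE=\ep T^{\kappa N}$. For $1\le K\le T$ let $\Lambda_K$ be the multiplier $|k|^N\min(|k|,K)$, and let $n=\lceil KT^{-1/5}\rceil$. By \eqref{gam}, we can cut $I_T$ into at most $2n$ intervals $I$ with $|I|\le T/n$ and $\|\gamma\|^2_{L^2(I)}\lesssim\be^2T^{-7/5}/n$. On each of them
\begin{equation}\label{short}
\|\gamma\|_{L^1(I)}+\|\gamma\|_{L^2(I)}\lesssim\be/K .
\end{equation}

\begin{lemm}\label{smooth}
On each such interval, $\|\Lambda_K\nabla p\|_{L^2(I\times\T^2)}+\|\Lambda_KG\|_{L^2(I\times\T^2)}\lesssim\cE$.
\end{lemm}

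\begin{proof}
Each term of $F$ and of $G-\nabla p$ is a component of $w$, at frequency $j$, times a component of $G$ or $\nabla p$, at frequency $l$. Let $k=j+l$, and call the part where $|k|>2|l|$ the \emph{transport part}. There $\Lambda_K(k)\lesssim K|j|^N$. So $\Lambda_K$ of the transport part is $O(K\gamma\cE)$ in $L^2(\T^2)$, and by \eqref{short} it is $O(\cE)$ in $L^1(I;L^2)\cap L^2(I;L^2)$. In the remaining part $\Lambda_K(k)\lesssim\Lambda_K(l)$.

Now use \eqref{duh} from the left endpoint of $I$, and Proposition \ref{st}. Part (a) handles the data, and part (b) the transport parts. For the remaining parts we use (c) for $F_2$, (b) and \eqref{gam} for $h_xp_v$, and (d) with $m=g_j$ for $h_vp_x$. The norm of $g_j$ in (d) is $O(\mu_j)$ by Proposition \ref{prof}(a). If $X$ is the quantity to be estimated, we get $X\lesssim\cE+A\ep X$.
\end{proof}

We need one fact about paths $f$ in a weighted $L^2$ space. Define
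$$[f]=\sup_t\|f\|+\sup_{t_0<t_1<\cdots}\Big(\sum_i\|f(t_{i+1})-f(t_i)\|^2\Big)^{1/2},\qquad
\|m\|_{BV}=\sup_t\|m\|_\infty+\int\|\p_tm\|_\infty dt .$$
Minkowski's inequality gives $[mf]+[\int^tm\,df]\lesssim\|m\|_{BV}[f]$. For every integer $i\ge1$,
\begin{equation}\label{young}
\Big|\int\la f,\p_tZ\ra\,dt\Big|\lesssim[f]\Big(i\,[Z]+2^{-i/2}\int\|\p_tZ\|\,dt\Big).
\end{equation}
Indeed, bisect the interval $i$ times into pieces with equal values of $\int\|\p_tZ\|$. By Cauchy--Schwarz, successive Riemann sums differ by at most $[f][Z]$. The last one differs from the integral by at most $2^{-i/2}[f]\int\|\p_tZ\|$.

\begin{prop}\label{energy}
$\|W(t)\|_2^2\lesssim\epsilon^2+A\ep^3\la t\ra^{2\kappa N}$.
\end{prop}

\begin{proof}
Let
$$M=\begin{pmatrix}(1+h_x^2)/\sigma&h_x\\h_x&\sigma\end{pmatrix},\qquad E=\int MW\cdot W\approx\|W\|_2^2 .$$
It suffices to show that $E$ changes by $O(A\ep\cE^2)$ within each $I_T$. Call a term \emph{acceptable} if its integral over $I_T$ obeys this bound. Proposition \ref{prof}(d), \eqref{gam} and Lemma \ref{smooth} with $K=T$ show that
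\begin{equation}\label{acc}
(\gamma+\|U'h\|_{(4)})\cE^2\qquad\text{and}\qquad\|h\|_{(4)}\|\Lambda_TG\|_2\,\cE
\end{equation}
are acceptable. For the second, note that $\|\Lambda_TG\|_{L^2_TL^2}\lesssim T^{2/5}\cE$.

For every vector $X$ we have $M(X+X_1w)=X+X_2\nabla h$. Also $\int W\cdot\p^{N+1}\nabla p=0$. So in \eqref{sys} the terms with $N+1$ derivatives on $G$ cancel, and with $a=N+1-b$,
\begin{equation}\label{Edot}
\frac12\dot E=\frac12\int(D_tM)W\cdot W+\sum_{b=1}^{N+1}\binom{N+1}b\int\big(\p^aG_1\,MW\cdot\p^bw-\p^aG_2\,W\cdot\nabla\p^bh\big).
\end{equation}
We have $|D_tM|\lesssim\gamma$. In the terms with $b=N+1$ we integrate by parts, using $\div W=0$ and $|\nabla G_2|\lesssim\gamma+|U'h_x|$. All of these are acceptable.

Now let $1\le b\le N$. For each fixed $v$ we have the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|\p^af\,\p^bf'\|_{L^2_x}\lesssim\|\p f\|_{L^\infty_x}\|\p^Nf'\|_{L^2_x}+\|\p f'\|_{L^\infty_x}\|\p^Nf\|_{L^2_x}.
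\end{equation}
Let $\flat$ denote the projection onto frequencies $|k|<T$. By Lemma \ref{first}, $\|\p^N(G-G^\flat)\|_2\lesssim\cE/T$. So we may replace $G$ by $G^\flat$ in these terms.

\emph{Step 1: The terms with $G_2$.} Integration by parts turns them into $\int\p^bh\,W\cdot\p^a(\nabla G_2)^\flat$. By \eqref{CR}, $\nabla G_2=\mathcal B(w)\p G+U'\mathcal C(h_x)$, with $\mathcal B,\mathcal C$ smooth and $\mathcal C(0)=0$. In the part containing $U'$ we apply \eqref{GN} and attach $U'(v)$ to the factor in $L^\infty$. This gives $\|U'h\|_{(4)}\cE^2$. In the other part, the frequency splitting of Lemma \ref{smooth} gives
$$\|\p^N(\mathcal B(w)\p G)^\flat\|_2\lesssim\|\Lambda_TG\|_2+\gamma\cE .$$
By \eqref{GN} and \eqref{acc}, both parts are acceptable.

\emph{Step 2: Reduction of the terms with $G_1$.} We have
$$MW\cdot\p^bw=\sigma^{-1}W_1\p^bh_v+O\big(|W|(|h_x||\p^bw|+|\p^bh_x|)\big).$$
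With $P=p_x=G_1+h_xG_2$, we also have $\|\p^N(P-G_1)\|_2\lesssim\|h\|_{(4)}\|\Lambda_TG\|_2+\gamma\cE$. By \eqref{GN} and \eqref{acc}, it remains to estimate
$$\int\p^aP^\flat\,\p^bh_v\,\sigma^{-1}W_1 .$$
The frequencies $|l|\le2T^\kappa$ of $P$ give an acceptable term, by \eqref{GN} and (B1). Split the rest into dyadic blocks $P_K$ with $T^\kappa\le K<T$. For each block, the frequencies $|j|\ge K$ of $h_v$ contribute $O(K^{-2}\gamma\cE^2)$, which is acceptable after summing in $K$. We are left with
\begin{equation}\label{mainterm}
\int f\,m\,W_1,\qquad f=K^{b-1}\p^aP_K,\qquad m=K^{1-b}\sigma^{-1}\p^b(h_v)_{|j|<K}.
\end{equation}
Write $W_1=(1+K^{-1}\p)^2Y$ and move the derivatives onto $fm$. This gives a bounded number of terms $\int fmY$, in which $f$ and $m$ carry at most two factors $K^{-1}\p$. We keep the same letters for them.

\emph{Step 3: The main term.} Fix one of the intervals $I$ associated with $K$. We work in $L^2(\varpi\,dx\,dv)$, where
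$$\varpi=|U'|+(KT/n)^{-1/2}.$$
By Proposition \ref{prof}(a),(b) with $\eta=\delta$,
\begin{equation}\label{mBV}
\|\tilde m/\varpi\|_{BV}\lesssim\be T^{3\delta}(K/n)^{1/2}.
\end{equation}
For every interval $J\subset I$,
\begin{equation}\label{onshell}
\int\Big|\int_Je^{iltU}P_l\,dt\Big|^2\varpi\,dv\lesssim(1+|l|/K)\,\|\nabla p_l\|^2_{L^2(J;L^2_v)} .
\end{equation}
Indeed, $\|P_l\|_\infty^2\lesssim|l|\|\nabla p_l\|_2^2$, and the same holds for the Fourier transforms in time. Where $\varpi\le2|U'|$, take $U$ as the variable and use Plancherel's theorem. The rest of $\T$ has $\varpi\,dv$-measure $O(n/(KT))$, and there we use Cauchy--Schwarz and $|J|\le T/n$.

Let $Z=\int^t\tilde f\,dt$ be the primitive which vanishes at the left endpoint of $I$. By \eqref{onshell} and Lemma \ref{smooth},
$$[Z]\lesssim\cE/K,\qquad\int_I\|\p_tZ\|\,dt\lesssim T^{1/2}\cE/K .$$
We claim that $[\tilde Y]\lesssim\cE$. By \eqref{sys} and \eqref{F},
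$$\p_t\tilde Y_k=\beta(k)\,e^{iktU}(\sigma P-h_xp_v)_k,\qquad|\beta(k)|\lesssim\Lambda_K(k)/(1+|k|/K).$$
The transport parts, and the remaining part of $h_xp_v$, contribute $O(\cE)$ to the total variation of $\tilde Y$. This follows from \eqref{short}, \eqref{gam} and Lemma \ref{smooth}. The remaining part of $\sigma P$ contributes $\sum_j\int^t\varsigma_j\,dZ^{j}$, where $Z^j$ has Fourier coefficients
$$\mathbf 1_{|j+l|\le2|l|}\,\beta(j+l)\int^te^{ilsU}P_l\,ds\qquad\text{at frequency }j+l .$$
By \eqref{onshell} and Lemma \ref{smooth}, $[Z^j]\lesssim\la j\ra\cE$. Since $\|\varsigma_j\|_{BV}\lesssim\la j\ra^{-14}$, the claim follows.

Now apply \eqref{young} with $2^i\approx T$ to the paths $(\tilde m/\varpi)\tilde Y$ and $Z$. Use \eqref{mBV} and sum over the $2n$ intervals. The time integral of \eqref{mainterm} is then at most
$$C\be T^{3\delta}\log(2T)\,(n/K)^{1/2}\cE^2 .$$
Since $n/K\le K^{-1}+T^{-1/5}\le2T^{-\kappa}$ and $3\delta<\kappa/2$, the sum over $K$ is $O(\be\cE^2)$.
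\end{proof}

For $A$ large and $\epsilon_0$ small, Proposition \ref{energy} improves (B2).

\subsection{Decay of the pressure}

\begin{prop}\label{pressure}
$\big\|\|\nabla p\|_{(40,2)}\big\|_{L^2_T}\lesssim(\epsilon+A^2\ep^2)T^{-1+\delta}$.
\end{prop}

\begin{proof}
The zero mode of $q_2$ vanishes, so that of $\nabla p$ is bounded by $\|F_2\|_2\lesssim\be\|G\|_2$. For $k\ge1$ we use \eqref{duh} with $t_0=0$. The data contribute $O(\epsilon T^{-1+\delta})$, by Propositions \ref{st}(a) and \ref{dec}. The forcing is
$$F_k=\sum_{j+l=k}e^{-ijsU}g_jP_l\,e_1-(h_xp_v)_ke_1+F_{2,k}e_2,\qquad P=p_x .$$
Let $T_j=(T-1)/(100\la j\ra)$. We call the $j$-th term of the sum \emph{late} for $s\ge T_j$ and \emph{early} otherwise. For the other two terms we use the threshold $(T-1)/100$. Throughout we take $(r,\eta)=(80,10^{-3})$, so $\mu_j=\be\la j\ra^{-55}$.

\emph{Step 1: Late terms.} By Proposition \ref{st}(d), Proposition \ref{prof}(a) and (B1), the sum contributes
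$$\lesssim\sum_j\la j\ra^{42}\mu_j\,\ep\la T_j\ra^{-1+\delta}\lesssim\be\ep T^{-1+\delta}.$$
For $F_2$ we use Proposition \ref{st}(c). For $h_xp_v$ we use Proposition \ref{st}(b) and \eqref{gam}. Both contribute $O(A\ep^2T^{-1+\delta})$.

\emph{Step 2: Early terms other than the sum.} Now $T\ge2$. If $t\in I_T$ and $s$ is early, then $k(t-s)\ge R:=k(T-1)/2$. By Proposition \ref{dec} and Minkowski's inequality, an early forcing $(e^{i\tau_0U}F_1,F_2)$ with $|\tau_0(s)|\le R/2$ contributes to $\|\nabla p_k\|_{L^2_TL^2}$ at most
\begin{equation}\label{early}
Ck^4T^{-1+\delta}\int\big(\|F_1\|_{\Lip}+|\tau_0|^{1/2}|F_1|_{\cri}+\|F_2\|_\infty\big)\,ds .
\end{equation}
We have $\|F_2\|_{(50)}\lesssim\be\gamma$. Proposition \ref{prof}(a) gives $\|\sigma_v\|_{(50)}\lesssim\be\la s\ra$. Since $p_v=\sigma G_2$, \eqref{CR} then gives
$$\|h_xp_v\|_{(50)}+\|\p_v(h_xp_v)\|_{(50)}\lesssim A\ep\gamma+\la s\ra\|h\|_{(92)}\gamma+\|h\|_{(92)}^2 .$$
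By \eqref{gam}, the time integrals of these bounds are $O(A^2\ep^2)$. So \eqref{early} with $\tau_0=0$ handles both terms.

\emph{Step 3: Early terms of the sum.} Let $s'=\min(s,T^{9/10})$. The difference $g_j(s)-g_j(s')$ vanishes for $s\le T^{9/10}$. By Proposition \ref{prof}(a), its norm in Proposition \ref{st}(d) is $O(\mu_jT^{-9/50})$. With (B1), it contributes $O(\be\ep T^{-9/50-9/10+\delta})$, which is better than required.

For $g_j(s')$ we use Proposition \ref{prof}(c) and \eqref{early}. The term $a_j(s')P_l(s)$ has $\tau_0=-js$, and $\la s\ra/\la s'\ra\lesssim\la s\ra^{1/10}$. The terms $a_{j,l'}(s'')P_l(s)$, with $s''\le s'$, vanish at the critical points. If $|l's''|\le T/100$, we take $\tau_0=l's''-js$. Otherwise $|l'|\ge T^{1/10}/100$. We then take $\tau_0=-js$ and absorb $e^{il's''U}$ into the amplitude, which multiplies its Lipschitz norm by $O(|l's''|)=O(|l'|^{10})$. In every case $|\tau_0|\le R/2$. Altogether the integrand in \eqref{early} is
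$$\lesssim\la j\ra^{1/2}\mu_j\la s\ra^{1/20+3\eta}\|P_l(s)\|_{\Lip}\lesssim\be\la j\ra^{-54}\la l\ra^{-88}\la s\ra^{1/10}\gamma(s).$$
By \eqref{gam}, $\int\la s\ra^{1/10}\gamma\,ds\lesssim\be$. Summing in $j$ and $l$ with the weight $k^{44}$ gives $O(\be^2T^{-1+\delta})$.
\end{proof}

\subsection{Finishing off the proof}
Choose $A$ large and then $\epsilon_0$ small. Propositions \ref{prof}, \ref{energy} and \ref{pressure} improve (B1)--(B4), which hold for small $T_*$. By continuity they hold as long as the solution is smooth. In particular $\sigma\ge1/2$, so the curves remain graphs and $\|\nabla\rho\|_\infty$ stays bounded. The solution is therefore global.

At the point $(x,v+h)$ we have
$$\rho=U(v),\qquad\rho_x=-U'h_x/\sigma,\qquad\rho_y=U'/\sigma,\qquad u_2=-G_2 .$$
Since $\Delta\Pi=\rho_x$, we also have $\|\nabla\Pi\|_\infty\lesssim\|h_x\|_\infty$. So (1) follows from (B4) and \eqref{gam}. Statement (2) follows from Proposition \ref{prof}(d) and (B1), after replacing $\delta$ by $\delta/4$. By Proposition \ref{prof}(a),(b), $g$ converges to a limit $g_\infty$ which vanishes on the critical lines, and $\|g-g_\infty\|_{(2)}\lesssim\be\la t\ra^{-1/2+\delta}$. This proves (3).

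For (4), note that $\p_x\zeta\not\equiv0$ means $w(0)\ne0$. The identity \eqref{Edot} also holds with $N=0$, and then only the term $b=N+1$ is present. Thus $E_0=\int Mw\cdot w$ satisfies
$$|\dot E_0|\lesssim(\gamma+\|U'h\|_{(4)})E_0 .$$
By Proposition \ref{prof}(d), $E_0(t)\gtrsim\la t\ra^{-C\be}E_0(0)$. If $g_\infty$ vanished, we would have $E_0(t)\lesssim\la t\ra^{-1+2\delta}$, a contradiction. So $g_\infty\ne0$. As it has zero mean in $x$, also $\p_xg_\infty\neq0$.

Finally, $\rho_{yy}=U''\sigma^{-2}-U'\sigma_v\sigma^{-3}$, and by Proposition \ref{prof}(a),
$$\widetilde{\sigma_v}=-tU'\p_xg+O(\la t\ra^{1/2+\delta}).$$
Hence $\liminf_{t\to\infty}t^{-1}\|\rho\|_{H^2}\gtrsim\|(U')^2\p_xg_\infty\|_2>0$. Since $\|\rho\|_{H^1}$ is bounded, interpolation gives (4) for all $m\ge2$. This completes the proof of Theorem \ref{main}.\qed

\end{document}
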